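\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb C}
\def\bH{\mathbb H}
\def\bR{\mathbb R}
\def\cH{\mathcal H}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\fg{\mathfrak g}
\def\Gh{\widehat G}
\def\id{\mathrm I}
\def\db{\bar\partial_b}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Limiting Sobolev inequalities on graded Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the homogeneous left-invariant systems $A$ of order $k$ on a stratified Lie group for which $\|Au\|_{L^1}$ controls the horizontal derivatives of order $k-1$ of $u$ in $L^{Q/(Q-1)}$. They are the systems satisfying the Rockland condition and a cancellation condition on the unitary dual. The method consists in evaluating the defect measure of a concentrating sequence on a $0$-homogeneous symbol attached to $A$. It also gives Lorentz, Hardy and $L^\infty$ estimates on all graded groups. As an application, we obtain the $L^1$ inequality for the tangential Cauchy--Riemann complex of the Heisenberg group $\bH_n$ in the borderline degrees $1$ and $n-1$.
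\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about Sobolev inequalities on nilpotent Lie groups whose right-hand side is the $L^1$-norm of a differential operator. Singular integrals are not bounded on $L^1$, so hypoellipticity alone does not give such inequalities. Our purpose is to find the missing condition. We take our lead from the work of Fermanian-Kammerer and Fischer~\cite{FF}, where concentration and oscillation on a graded group are described by positive functionals on $0$-homogeneous symbols, that is, by operator-valued measures on the unitary dual modulo dilations.

\smallskip

We begin with the Euclidean situation. Let $A$ be a homogeneous operator of order $k$ with constant coefficients on $\bR^n$, $n\geq2$, taking $V$-valued functions to $E$-valued functions. Van Schaftingen~\cite{VS} proved that the inequality $\|\nabla^{k-1}u\|_{n/(n-1)}\leq C\|Au\|_1$ holds exactly when the symbol $A(\xi)$ is injective for $\xi\neq0$ and
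\begin{equation}\label{eq_euclid}
\bigcap_{\xi\neq0}A(\xi)V=\{0\}.
\end{equation}
This covers the Gagliardo--Nirenberg inequality and the div-curl inequalities of Bourgain and Brezis~\cite{BB} and of Lanzani and Stein~\cite{LS}. Hardy inequalities were added in~\cite{BVS}, the $L^\infty$ endpoint in~\cite{Ra}, and the optimal Lorentz and Besov estimates in~\cite{HS,St}.

On stratified groups, the subject starts with the estimate of Chanillo and Van Schaftingen~\cite{CVS} for divergence-free fields. Particular complexes were then treated: the $\db$-complex in~\cite{Yu,WY}, and Rumin's complex on Heisenberg groups in~\cite{BFP} and the references therein. The closest result to ours is that of Van Schaftingen and Yung~\cite{VSY}. They prove the Sobolev and Hardy inequalities when $A$ is maximally hypoelliptic and $LA=0$ for a differential operator $L$ whose commutative symbol is cocancelling, meaning that the kernels of the matrices $L(\xi)$ have trivial intersection. This condition only involves the characters of the group, and it is only sufficient. As far as we know, no necessary and sufficient condition was available on any non-abelian group. Let us also mention that the singular part of measures satisfying a left-invariant equation has recently been described in~\cite{DGMV}; this is a different, qualitative, question.

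\medskip

We solve the problem on every stratified group $G$ of homogeneous dimension $Q\geq2$. Theorem~\ref{thm_main} states that
\begin{equation}\label{eq_sobolev}
\|\nabla^{k-1}u\|_{L^{Q/(Q-1)}}\leq C\|Au\|_{L^1},\qquad u\in C_c^\infty(G;V),
\end{equation}
holds if and only if $\pi(A)$ is injective on smooth vectors for every non-trivial irreducible unitary representation $\pi$, and no vector $e\neq0$ of $E$ satisfies
\begin{equation}\label{eq_cancel_intro}
e\otimes\cH_\pi\subset\overline{\Ran\pi(A)}\qquad\text{for all these }\pi .
\end{equation}
For Rockland systems on any graded group, Theorem~\ref{thm_graded} gives the exact conditions for the Lorentz, Hardy and $L^\infty$ estimates. We claim no novelty when the group is abelian.

The representations of infinite dimension produce inequalities with no Euclidean counterpart. For instance, $(0,q)$-forms on $\bH_n$ satisfy
$$
\|u\|_{L^{Q/(Q-1)}}\leq C\big(\|\db u\|_{L^1}+\|\db^*u\|_{L^1}\big)
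\qquad\text{for all }1\leq q\leq n-1 .
$$
The degrees $1$ and $n-1$ are excluded in the $L^1$ inequalities of~\cite{Yu,WY}, and the analogous inequality for the de Rham complex is false in degree~$1$. For $n=2$ the system is square and no differential operator $L\neq 0$ annihilates its range. So no criterion based on such operators could be necessary.

\medskip

The role of $L$ is taken here by the orthogonal projection $P(\pi)$ onto the closure of $\Ran\pi(A)$, which is a $0$-homogeneous symbol. A sequence concentrating at a point with polarisation $e$ has a defect measure which sees the whole dual. We evaluate it on $\id-P$, as in the localisation principle of~\cite[\S7.2]{FF}, and obtain a non-negative Hermitian form in $e$ whose kernel is the space defined by~\eqref{eq_cancel_intro}. When the form is definite, it provides a Schwartz kernel which annihilates the range of $A$ and equals the identity at the origin. We construct these objects directly, so that the theorems of~\cite{FF} are not needed in the proofs.

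We then show that such a kernel forces an estimate summable over all scales. Subtracting an annihilating test function is a device used in~\cite{BVS}. Playing non-concentration against the loss of $L^1$-norm under averaging is the idea of Ayoush, Stolyarov and Wojciechowski~\cite{ASW} for martingales and of Stolyarov~\cite{St} on $\bR^n$. The argument of~\cite{St} rests on a monotonicity formula for the Euclidean heat equation; ours needs no such formula.

\medskip

The plan is the following. Section~\ref{sec_prelim} gathers the notation and the known results that we use. Section~\ref{sec_symbol} is devoted to the symbol $P$ and Section~\ref{sec_scales} to the estimate across scales. The main results are stated and proved in Section~\ref{sec_main}, and Section~\ref{sec_app} contains applications.

\medskip

\noindent{\it Convention:} $V$, $E$ and $E'$ are complex Hermitian spaces of finite dimension; real systems are covered by complexification. We write $\|\cdot\|_p$ and $\|\cdot\|_{p,1}$ for the norms of $L^p$ and of the Lorentz space $L^{p,1}$, and $p'=p/(p-1)$.

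\section{Preliminaries: graded Lie groups and Rockland systems}\label{sec_prelim}

In this section, we fix the notation and quote what we need from harmonic analysis on nilpotent groups. General references are~\cite{FS,FR,CG}.

\subsection{Graded Lie groups}

Let $G$ be a connected, simply connected Lie group with graded Lie algebra $\fg=\oplus_{j\geq1}\fg_j$. We denote by $0$ its identity, by $x\mapsto rx$ its dilations and by $Q=\sum_j j\dim\fg_j$ its homogeneous dimension. By~\cite{HeSi}, there is a homogeneous norm with $|x^{-1}|=|x|$ and $|xy|\leq|x|+|y|$; we set $B(r)=\{|x|\leq r\}$. The group is \emph{stratified} when $\fg_1$ generates $\fg$. In that case we fix a basis $(X_i)$ of $\fg_1$, and $\nabla^ju$ is the collection of the derivatives $X_{i_1}\cdots X_{i_j}u$.

For a function $\kappa$ on $G$ and $r>0$, we use two rescalings:
$$
\kappa^{(r)}(x)=\kappa(r^{-1}x),\qquad \kappa_{(r)}=r^{-Q}\kappa^{(r)} .
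$$
Since the weights of the dilations are at least $1$, a Schwartz function $\kappa$ satisfies, for every $a\geq0$,
\begin{equation}\label{eq_mvt}
|\kappa(y^{-1}x)-\kappa(x)|\leq C_a|y|(1+|x|)^{-a},\qquad |y|\leq1 .
\end{equation}
In particular, if $\kappa(0)=0$ then $|\kappa(x)|\leq C\min(|x|,|x|^{-Q-2})$.

The operator with (possibly matrix-valued) kernel $\kappa$ is
$$
f\longmapsto f*\kappa(x)=\int_G\kappa(y^{-1}x)f(y)\,dy .
$$
Its adjoint has kernel $\kappa(x^{-1})^*$.

\subsection{The Fourier transform}

We denote by $\Gh$ the unitary dual, by $\mu$ the Plancherel measure and by $1$ the trivial representation. For $\pi\in\Gh$, the space of smooth vectors is $\cH_\pi^\infty\subset\cH_\pi$, and $r\cdot\pi$ is the representation $x\mapsto\pi(rx)$. The \emph{symbol} of an operator $S$ with Schwartz kernel $\kappa$ is
$$
\pi(S)=\widehat\kappa(\pi)=\int_G\kappa(x)\otimes\pi(x)^*dx .
$$
It is bounded and takes its values in the smooth vectors. Symbols respect adjoints and compositions, including compositions with left-invariant differential operators. A Schwartz function $\kappa$ vanishes if $\widehat\kappa$ vanishes $\mu$-almost everywhere, and in the scalar case
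\begin{equation}\label{eq_inversion}
\kappa(0)=\int_{\Gh}\tr\widehat\kappa(\pi)\,d\mu(\pi).
\end{equation}

We fix a scalar positive Rockland operator $\cR$, of degree $\nu$; on a stratified group, $-\sum X_i^2$ will do. For $\pi\neq1$, the spectrum of $\pi(\cR)$ is a discrete subset of $(0,\infty)$. If $\chi\in C_c^\infty(\bR)$, the operator $\chi(\cR)$ has a Schwartz kernel $\phi$ by Hulanicki's theorem~\cite{Hu}, its symbol is $\chi(\pi(\cR))$, and the kernel of $\chi(r^\nu\cR)$ is $\phi_{(r)}$; see~\cite[Ch.~4]{FR}.

We also fix $\Theta\in C_c^\infty(\bR)$ equal to $1$ near $0$, and we denote by $\theta$ the kernel of $\Theta(\cR)$. Then $\int\theta=1$, so that the functions $\theta_{(1/m)}-\theta_{(m)}$ are bounded in $L^1$ and converge to $\delta_0$ as $m\to\infty$.

\subsection{Rockland systems}

A \emph{system of degree $k$} is a matrix of left-invariant differential operators which are all homogeneous of degree $k$. Throughout, $A$ is a system of degree $k\geq1$ taking $V$-valued functions to $E$-valued functions.

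\begin{definition}
The system $A$ is \emph{Rockland} if $\pi(A)$ is injective on $V\otimes\cH_\pi^\infty$ for every $\pi\in\Gh\setminus\{1\}$.
\end{definition}

In this case $A^*A$ is a non-negative Rockland system of degree $2k$. We use the following consequence of the theorem of Helffer and Nourrigat~\cite{HN}; see~\cite[Ch.~4]{FS} and~\cite[\S4.2]{FR} for scalar operators, and~\cite{DH} for systems.

\begin{theorem}\label{thm_heat}
If $A$ is Rockland, then $A^*A$ is essentially self-adjoint on $C_c^\infty(G;V)$, and there is $h\in\cS(G;\End V)$ such that $e^{-tA^*A}$ has kernel $h_{(r)}$ for $t=r^{2k}$, $r>0$.
\end{theorem}

\begin{lemma}\label{lem_repro}
Let $A$ be Rockland and let $T$ be a system of degree $k-\ell$ on $V$-valued functions, with $0<\ell\leq Q$. Let $\eta$ be the Schwartz kernel of $2k\,Te^{-A^*A}A^*$. Then, for $u\in\cS(G;V)$,
\begin{equation}\label{eq_repro}
Tu=\int_0^\infty r^\ell\,(Au)*\eta_{(r)}\,\frac{dr}r .
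\end{equation}
If $\ell<Q$, then $Tu=(Au)*K$, where $K=\int_0^\infty r^\ell\eta_{(r)}\frac{dr}r$ is continuous away from $0$ and homogeneous of degree $\ell-Q$.
\end{lemma}

\begin{proof}
We integrate the identity $-\partial_tTe^{-tA^*A}u=Te^{-tA^*A}A^*Au$ and set $t=r^{2k}$. The distribution $Te^{-tA^*A}u$ tends to $Tu$ as $t\to0$ and to $0$ as $t\to\infty$. The integral in~\eqref{eq_repro} converges absolutely and uniformly: $(Au)*\eta_{(r)}$ is bounded for $r\leq1$, and it is $O(r^{-Q-1})$ for $r\geq1$ because $\int Au=0$. The last statement follows from Fubini's theorem and $\int_0^\infty r^\ell|\eta_{(r)}(x)|\frac{dr}r\leq C|x|^{\ell-Q}$.
\end{proof}

\section{The homogeneous symbol of the range}\label{sec_symbol}

In this section, we define cancellation, and we show that it can be read on the defect measure of a concentrating sequence.

\subsection{Cancelling systems}

Let $\Ran\pi(A)=\pi(A)(V\otimes\cH_\pi^\infty)$, and let $P(\pi)$ be the orthogonal projection of $E\otimes\cH_\pi$ onto the closure of this space. Since $(r\cdot\pi)(A)=r^k\pi(A)$, the field $P$ is $0$-homogeneous: $P(r\cdot\pi)=P(\pi)$.

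\begin{definition}
We denote by $E_A$ the space of the vectors $e\in E$ such that $e\otimes\cH_\pi\subset\overline{\Ran\pi(A)}$ for every $\pi\in\Gh\setminus\{1\}$. The system $A$ is \emph{cancelling} if $E_A=\{0\}$.
\end{definition}

On $\bR^n$, this is condition~\eqref{eq_euclid}. The next statement says that the range of $A$ can concentrate in the directions of $E_A$, and provides an obstruction in the other directions.

\begin{proposition}\label{prop_alternative}
Let $A$ be Rockland.
\begin{enumerate}
\item For each $e\in E_A$ and $m\geq1$, there is $u_m\in\cS(G;V)$ such that
$$
Au_m=(\theta_{(1/m)}-\theta_{(m)})\,e .
$$
\item There is $\zeta\in\cS(G;\End E)$ such that
$$
(Au)*\zeta^{(r)}=0,\qquad u\in\cS(G;V),\ r>0,
$$
each $\zeta(x)$ vanishes on $E_A$ and has range in $E_A^\perp$, and $\zeta(0)$ is the orthogonal projection onto $E_A^\perp$.
\end{enumerate}
\end{proposition}

The proof relies on the fact that $P$ becomes a Schwartz kernel after localisation in frequency.

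\begin{lemma}\label{lem_decomposition}
Let $A$ be Rockland and $\chi\in C_c^\infty(0,\infty)$. There are operators $S$ and $Y$ with Schwartz kernels such that, on $E$-valued functions,
$$
\chi(\cR)=AS+Y\qquad\text{and}\qquad A^*Y=0 .
$$
Moreover $\pi(Y)=(\id-P(\pi))\,\chi(\pi(\cR))$ for every $\pi\in\Gh$.
\end{lemma}

\begin{proof}
Let $S_t=e^{-tA^*A}A^*\chi(\cR)$ and $t=r^{2k}$. We claim that every Schwartz seminorm of the kernel of $S_t$ is bounded for $t\leq1$ and rapidly decreasing as $t\to\infty$. We may define the seminorms with right-invariant derivatives, which fall on the first factor of a convolution. Each seminorm of $\phi*\kappa$ is then at most $C_\phi\int(1+|x|)^a|\kappa|$, with $a$ depending only on the seminorm.

For $t\leq1$, we apply this with $\phi$ the kernel of $A^*\chi(\cR)$ and $\kappa=h_{(r)}$. For $t\geq1$, we write $\chi(\cR)=\cR^j\chi_j(\cR)$ with $\chi_j(\lambda)=\lambda^{-j}\chi(\lambda)$, and we take for $\phi$ the kernel of $\chi_j(\cR)$. The operator $e^{-tA^*A}A^*\cR^j$ has a kernel of the form $r^{-k-j\nu}\kappa_{(r)}$ with $\kappa$ Schwartz and independent of $t$. The seminorm is thus $O(r^{a-j\nu})$, and $j$ is arbitrary. This proves the claim.

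Hence $S=\int_0^\infty S_t\,dt$ has a Schwartz kernel, and
$$
A^*AS=-\int_0^\infty\partial_tS_t\,dt=A^*\chi(\cR).
$$
So $Y=\chi(\cR)-AS$ satisfies $A^*Y=0$. In the identity
$$
\chi(\pi(\cR))=\pi(A)\pi(S)+\pi(Y),
$$
the first term has range in $\Ran\pi(A)$, because $\pi(S)$ takes its values in the smooth vectors. The second has range orthogonal to $\Ran\pi(A)$, because $\pi(A^*)\pi(Y)=0$. This gives the formula for $\pi(Y)$.
\end{proof}

\subsection{The state of a concentrating sequence}

We can now prove the proposition.

\begin{proof}[Proof of Proposition~\ref{prop_alternative}]
Let $y$ be the kernel of the operator $Y$ of Lemma~\ref{lem_decomposition}. For $e\in E_A$, the Fourier transform of $ye$ vanishes at every $\pi\neq1$, so $ye=0$. With the choice $\chi(\lambda)=\Theta(m^{-\nu}\lambda)-\Theta(m^\nu\lambda)$, this gives Part (1): $u_m$ is the kernel of $S$ applied to $e$.

For Part (2), we choose $\chi=\chi_0^2$, with $\chi_0\in C_c^\infty(0,\infty)$ real and non-zero, and we set $M=y(0)\in\End E$. By~\eqref{eq_inversion}, for all $e\in E$,
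\begin{equation}\label{eq_state}
\langle Me,e\rangle=\int_{\Gh}\big\|(\id-P(\pi))\big(e\otimes\chi_0(\pi(\cR))\big)\big\|_{HS}^2\,d\mu(\pi),
\end{equation}
where $e\otimes\chi_0(\pi(\cR))$ is viewed as an operator from $\cH_\pi$ to $E\otimes\cH_\pi$. So $M$ is Hermitian and non-negative, and it vanishes on $E_A$.

Conversely, suppose that $Me=0$. By~\eqref{eq_state}, the Fourier transform of the Schwartz function $ye$ vanishes almost everywhere. Hence $ye=0$, and its Fourier transform vanishes at every representation. Evaluating it at $r\cdot\pi$ and using the homogeneity of $P$, we find
$$
(\id-P(\pi))\big(e\otimes\chi(r^\nu\pi(\cR))\big)=0,\qquad r>0 .
$$
For $\pi\neq1$, the ranges of the operators $\chi(r^\nu\pi(\cR))$ contain all the eigenvectors of $\pi(\cR)$. Therefore $e\in E_A$, and $\ker M=E_A$.

Let $\zeta_0(x)=y(x^{-1})^*$ be the kernel of $Y^*$. We have $Y^*A=0$, so $(Au)*\zeta_0^{(r)}=0$ for all $r>0$ by the homogeneity of $A$. The range of $\zeta_0(x)$ is orthogonal to $E_A$, since $y$ vanishes on $E_A$. The symbol $\chi(\pi(\cR))(\id-P(\pi))$ of $Y^*$ vanishes on $E_A\otimes\cH_\pi$ for $\pi\neq1$, so $\zeta_0(x)$ vanishes on $E_A$. Finally $\zeta_0(0)=M$, and we take $\zeta=(M|_{E_A^\perp})^{-1}\zeta_0$.
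\end{proof}

\begin{remark}
Let $\phi$ be the kernel of $\chi_0(\cR)$. According to~\cite[\S6.2]{FF}, the defect measure of the sequence $m^{Q/2}\phi(mx)e$ is carried by $x=0$ and has the density
$$
\Gamma_e(\pi)=ee^*\otimes\int_0^\infty\chi(r^\nu\pi(\cR))\,r^{Q-1}dr=c\;ee^*\otimes\pi(\cR)^{-Q/\nu}
$$
with respect to the angular part $\varsigma$ of the Plancherel measure. Formula~\eqref{eq_state} reads $\langle Me,e\rangle=\int\tr((\id-P)\Gamma_e)\,d\varsigma$. Thus $e\in E_A$ exactly when this defect measure is localised in the range of the symbol of $A$.
\end{remark}

\section{An estimate across scales}\label{sec_scales}

This section is devoted to the following result, which involves no differential operator.

\begin{theorem}\label{thm_scales}
Let $1<p<\infty$, let $\eta\in\cS(G;\Hom(E,E'))$, and let $\zeta\in\cS(G;\End E)$ satisfy $\zeta(0)=\id$. There is $C>0$ such that
$$
\int_0^\infty r^{Q/p'}\|f*\eta_{(r)}\|_p\,\frac{dr}r\leq C\|f\|_1
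$$
for every $f\in L^1(G;E)$ satisfying $f*\zeta^{(r)}=0$ for all $r>0$.
\end{theorem}

\subsection{Successive averages}

Let $w(x)=c(1+|x|)^{-Q-2}$, with $c$ such that $\int w=1$. This weight is symmetric and has a finite first moment.

\begin{lemma}\label{lem_weight}
\begin{enumerate}
\item If $F=g*w_{(r)}$ with $g\geq0$, then $F(xy)\leq CF(x)$ whenever $|y|\leq r$.
\item If $\lambda$ is a probability measure with $\int|y|\,d\lambda\leq ar$, then $\lambda*w_{(r)}\geq c_aw_{(r)}$.
\item If $\kappa$ is Schwartz and $0<r\leq s$, then $|\kappa^{(s)}-w_{(r)}*\kappa^{(s)}|\leq C_\kappa\,(r/s)\,w^{(s)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $w(xy)$ and $w(yx)$ are at most $(1+|y|)^{Q+2}w(x)$. This gives Part (1). It also gives Part (2), since $\lambda(B(2ar))\geq1/2$.

In Part (3), we may assume $s=1$. We must bound
$$
\int w_{(r)}(y)\,|\kappa(x)-\kappa(y^{-1}x)|\,dy .
$$
By~\eqref{eq_mvt}, the region $|y|\leq1$ contributes at most $Crw(x)$. For $|y|>1$ we have $w_{(r)}(y)\leq Cr^2w(y)$, so this region contributes at most $Cr^2(|\kappa|+w*|\kappa|)(x)\leq Cr^2w(x)$.
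\end{proof}

Let $N\geq1$ be an integer, to be chosen later. \emph{Until it is chosen, the constants $C$ do not depend on $N$.} We set $r_n=2^{Nn}$, $W_n=w_{(r_n)}$ and $f_0=f$, and for $n\geq1$,
$$
f_n=f_{n-1}*W_n,\qquad U_n=|f_{n-1}|*W_n,\qquad c_n=U_n-|f_n|\geq0 .
$$
The function $c_n$ records the cancellation at the $n$-th step, and $\|c_n\|_1=\|f_{n-1}\|_1-\|f_n\|_1$. Consequently
\begin{equation}\label{eq_gamma}
\gamma_n:=\sum_{l=1}^n2^{l-n}\|c_l\|_1\qquad\text{satisfies}\qquad\sum_{n\geq1}\gamma_n\leq2\|f\|_1 .
\end{equation}
To keep track of the finer scales, we also set
$$
\Sigma_n=\sum_{i=0}^{n-1}2^{i-n}|f_i|*W_n,\qquad
D_n=c_n*W_n+\sum_{l=1}^{n-1}2^{l-n}c_l*W_{l+1}*\cdots*W_n .
$$
Note that $U_n\leq2\Sigma_n$, and that Lemma~\ref{lem_weight}~(1) applies to $U_n$ and $D_n$ with $r=r_n$.

\begin{lemma}\label{lem_averages}
\begin{enumerate}
\item For $n\geq1$, we have $\Sigma_n\leq C(U_n+D_n)$ and $r_n^{Q/p'}\|D_n\|_p\leq C\gamma_n$.
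\item If $\kappa$ is Schwartz, $n\geq0$ and $r_n\leq s\leq r_{n+1}$, then
$$
|(f-f_n)*\kappa^{(s)}|\leq C_\kappa\frac{r_n}s\,r_{n+1}^Q\Sigma_{n+1}
\qquad\text{and}\qquad
|f*\kappa^{(s)}|\leq C_\kappa\,r_{n+1}^Q\Sigma_{n+1}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i<n$. Repeated use of $|f_{l-1}|*W_l=|f_l|+c_l$ gives
$$
|f_i|*W_{i+1}*\cdots*W_n=U_n+\sum_{i<l<n}c_l*W_{l+1}*\cdots*W_n .
$$
As the norm is subadditive, the first moment of $W_{i+1}*\cdots*W_{n-1}$ is at most $Cr_n$. By Lemma~\ref{lem_weight}~(2), the left-hand side is at least $C^{-1}|f_i|*W_n$. Multiplying by $2^{i-n}$ and summing over $i$ yields the bound for $\Sigma_n$. The bound for $D_n$ follows from Young's inequality and $\|W_n\|_p=Cr_n^{-Q/p'}$.

For Part (2), we write
$$
(f-f_n)*\kappa^{(s)}=\sum_{i=0}^{n-1}f_i*\big(\kappa^{(s)}-W_{i+1}*\kappa^{(s)}\big).
$$
We apply Lemma~\ref{lem_weight}~(3), together with $r_{i+1}\leq2^{i+1-n}r_n$ and $w^{(s)}\leq r_{n+1}^QW_{n+1}$. This proves the first estimate. The second follows, because $|f_n*\kappa^{(s)}|\leq C_\kappa r_{n+1}^QU_{n+1}$.
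\end{proof}

\subsection{The gain from one scale to the next}

The hypothesis on $f$ is used only in the next lemma.

\begin{lemma}\label{lem_gain}
Under the hypotheses of Theorem~\ref{thm_scales}, the numbers $a_n=r_n^{Q/p'}\|U_n\|_p$ satisfy
$$
a_n\leq CN^{-1/p'}a_{n+1}+CN^{1/p}\gamma_{n+1},\qquad n\geq1 .
$$
\end{lemma}

\begin{proof}
We write $\rho=r_{n+1}$, and we consider the local mass $b=|f_n|*1_{B(r_n)}$ and the function $F=N^{-1}U_{n+1}+D_{n+1}$. Let us first prove that
\begin{equation}\label{eq_pointwise}
b\leq C\rho^QF .
\end{equation}
We fix a smooth function $\psi$ with $1_{B(1/2)}\leq\psi\leq1_{B(1)}$ and set $s_j=2^jr_n$ for $1\leq j\leq N$, so that $s_N=\rho$. Then $b\leq|f_n|*\psi^{(s_j)}$ for each $j$.

We begin by moving the modulus outside the convolution. For a weight $\varphi\geq0$, let
$$
d(\varphi)=\int\varphi|f_n|-\Big|\int\varphi f_n\Big| .
$$
This quantity is positively homogeneous in $\varphi$, and it is non-decreasing in $\varphi$ by the triangle inequality. For $|y|\leq\rho$ and all $z$, we have $\psi^{(s_j)}(z^{-1}x)\leq C\rho^QW_{n+1}(z^{-1}xy)$. Therefore
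$$
|f_n|*\psi^{(s_j)}(x)-|f_n*\psi^{(s_j)}(x)|\leq C\rho^Qc_{n+1}(xy).
$$
After averaging over $y\in B(\rho)$, the right-hand side is at most $C\rho^Q(c_{n+1}*W_{n+1})(x)$, hence at most $C\rho^QD_{n+1}(x)$. Summing over $j$, we obtain
\begin{equation}\label{eq_deficit}
Nb\leq\sum_{j=1}^N|f_n*\psi^{(s_j)}|+CN\rho^QD_{n+1}.
\end{equation}

We now bound the sum without losing a factor $N$. The Schwartz function $\omega=\psi\,\id-\zeta$ vanishes at $0$, so $|\omega(x)|\leq C\min(|x|,|x|^{-Q-2})$. Summing geometric series gives
$$
\sum_{j=1}^N|\omega^{(s_j)}|\leq Cw^{(\rho)}=C\rho^QW_{n+1}.
$$
Since $f*\zeta^{(s_j)}=0$, Lemma~\ref{lem_averages}~(2) gives $|f_n*\zeta^{(s_j)}|\leq C2^{-j}\rho^Q\Sigma_{n+1}$. Hence
$$
\sum_{j=1}^N|f_n*\psi^{(s_j)}|\leq C\rho^Q(U_{n+1}+\Sigma_{n+1})\leq C\rho^Q(U_{n+1}+D_{n+1}).
$$
Together with~\eqref{eq_deficit}, this proves~\eqref{eq_pointwise}.

By Lemma~\ref{lem_weight}~(1), the values of $F$ on a ball $xB(\rho)$ are comparable to $F(x)$. In particular $F^{p-1}\leq CF^{p-1}*W_{n+1}$. Using this, the symmetry of $W_{n+1}$ and $U_{n+1}\leq NF$, we find
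$$
\int bF^{p-1}\leq Cr_n^Q\int|f_n|F^{p-1}\leq Cr_n^Q\int U_{n+1}F^{p-1}\leq CNr_n^Q\|F\|_p^p .
$$
By~\eqref{eq_pointwise}, $b^p\leq C\rho^{Q(p-1)}bF^{p-1}$. With Lemma~\ref{lem_averages}~(1), we deduce
$$
r_n^{-Q/p}\|b\|_p\leq CN^{1/p}\rho^{Q/p'}\|F\|_p\leq CN^{-1/p'}a_{n+1}+CN^{1/p}\gamma_{n+1}.
$$
Finally, Lemma~\ref{lem_weight}~(1) gives
$$
U_n\leq Cr_n^{-Q}U_n*1_{B(r_n)}=Cr_n^{-Q}\big(b+c_n*1_{B(r_n)}\big).
$$
Thus $a_n\leq Cr_n^{-Q/p}\|b\|_p+C\|c_n\|_1$, and we conclude with $\|c_n\|_1\leq2\gamma_{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_scales}]
We choose $N$ so large that the coefficient of $a_{n+1}$ in Lemma~\ref{lem_gain} is at most $1/2$; from now on the constants may depend on $N$. The sequence $(a_n)$ is bounded by Young's inequality, so iteration gives $a_n\leq C\sum_{l>n}2^{n-l}\gamma_l$. By~\eqref{eq_gamma} and Lemma~\ref{lem_averages},
$$
\int_1^\infty r^{Q/p'}\|f*\eta_{(r)}\|_p\,\frac{dr}r
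\leq C\sum_{n\geq1}r_n^{Q/p'}\|\Sigma_n\|_p
\leq C\sum_{n\geq1}(a_n+\gamma_n)\leq C\|f\|_1 .
$$
The function $x\mapsto\epsilon^Qf(\epsilon x)$ satisfies the same hypothesis as $f$ and has the same $L^1$-norm. Applying the estimate to it replaces the lower limit $1$ by $\epsilon$, and we let $\epsilon\to0$.
\end{proof}

\section{Limiting Sobolev inequalities}\label{sec_main}

In this section, we state and prove the main results. The two conditions on $A$ correspond to the two model sequences of~\cite[\S6]{FF}: cancellation rules out concentration, and the Rockland condition rules out oscillation.

\subsection{Main results}

\begin{theorem}\label{thm_main}
Let $G$ be a stratified group with $Q\geq2$ and let $A$ be a system of degree $k\geq1$. There is $C>0$ such that
$$
\|\nabla^{k-1}u\|_{Q/(Q-1)}\leq C\|Au\|_1\qquad\text{for all }u\in C_c^\infty(G;V)
$$
if and only if $A$ is Rockland and cancelling.
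\end{theorem}

For Rockland systems, we have a more precise statement on every graded group.

\begin{theorem}\label{thm_graded}
Let $G$ be a graded group, and let $A$, $T$, $\ell$, $\eta$ and $K$ be as in Lemma~\ref{lem_repro}. All the inequalities below are understood for $u\in C_c^\infty(G;V)$, with $C$ independent of $u$.
\begin{enumerate}
\item Suppose that $0<\ell<Q$ and set $p=Q/(Q-\ell)$. The following are equivalent:
\begin{enumerate}
\item $Ke=0$ for every $e\in E_A$;
\item $\|Tu\|_{p,1}\leq C\|Au\|_1$;
\item $\|Tu\|_p\leq C\|Au\|_1$;
\item $\||x|^{-\ell}Tu\|_1\leq C\|Au\|_1$.
\end{enumerate}
\item Suppose that $\ell=Q$. Then $\|Tu\|_\infty\leq C\|Au\|_1$ if and only if $\eta(0)e=0$ for every $e\in E_A$.
\end{enumerate}
In particular, all these inequalities hold when $A$ is cancelling.
\end{theorem}

Theorem~\ref{thm_main} will follow from Theorem~\ref{thm_graded} and from the next proposition.

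\begin{proposition}\label{prop_rockland}
Let $G$ be stratified with $Q\geq2$. If~\eqref{eq_sobolev} holds, then $A$ is Rockland.
\end{proposition}

\subsection{Concentration}

\begin{proof}[Proof of Theorem~\ref{thm_graded}]
Let $\zeta$ be given by Proposition~\ref{prop_alternative}. By density, each inequality extends from $C_c^\infty$ to $\cS$.

Assume (a). Let $f$ be the orthogonal projection of $Au$ onto $E_A^\perp$. By Lemma~\ref{lem_repro},
$$
Tu=f*K=\int_0^\infty r^{Q/p'}f*\eta_{(r)}\,\frac{dr}r .
$$
Moreover $f*\zeta^{(r)}=(Au)*\zeta^{(r)}=0$, so Theorem~\ref{thm_scales} applies to $f$, with $E_A^\perp$ in place of $E$. We choose $1<p_0<p<p_1<\infty$ with $2/p=1/p_0+1/p_1$. The interpolation inequality $\|g\|_{p,1}\leq C\|g\|_{p_0}^{1/2}\|g\|_{p_1}^{1/2}$ gives
$$
r^{Q/p'}\|g\|_{p,1}\leq C\big(r^{Q/p_0'}\|g\|_{p_0}+r^{Q/p_1'}\|g\|_{p_1}\big).
$$
Taking $g=f*\eta_{(r)}$ and integrating, we obtain (b). Now (b) implies (c), and it implies (d) because $|x|^{-\ell}$ belongs to $L^{p',\infty}$.

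Assume (c) or (d). Let $e\in E_A$ and let $u_m$ be given by Proposition~\ref{prop_alternative}. The norms $\|Au_m\|_1$ are bounded, and
\begin{equation}\label{eq_limit}
Tu_m=(\theta_{(1/m)}-\theta_{(m)})*Ke\longrightarrow Ke\qquad\text{in }L^1_{loc}.
\end{equation}
Indeed, $\theta_{(1/m)}$ is an approximate identity, and $\theta_{(m)}*Ke=O(m^{\ell-Q})$ uniformly. By Fatou's lemma, $|Ke|^p$ or $|x|^{-\ell}|Ke|$ is integrable. Both functions are homogeneous of degree $-Q$, so $Ke=0$. This proves Part (1).

Let $\ell=Q$, and suppose that $\eta(0)$ vanishes on $E_A$. Then $\omega=\eta-\eta(0)\zeta$ vanishes at $0$, so $\int_0^\infty|\omega^{(r)}(x)|\frac{dr}r$ is bounded uniformly in $x$. By~\eqref{eq_repro},
$$
Tu=\int_0^\infty(Au)*\omega^{(r)}\,\frac{dr}r ,
$$
and the $L^\infty$ estimate follows.

Conversely, let $e\in E_A$ and set $g(r)=(\theta e)*\eta^{(r)}(0)$. This continuous function tends to $0$ as $r\to0$ and to $\eta(0)e$ as $r\to\infty$. By~\eqref{eq_repro} and Frullani's formula,
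$$
Tu_m(0)=\int_0^\infty\big(g(mr)-g(r/m)\big)\frac{dr}r=2\log m\;\eta(0)e .
$$
Hence the $L^\infty$ estimate forces $\eta(0)e=0$.
\end{proof}

\subsection{Oscillations}

\begin{proof}[Proof of Proposition~\ref{prop_rockland}]
Suppose that $\pi(A)\xi=0$ for some $\pi\neq1$ and some non-zero $\xi\in V\otimes\cH_\pi^\infty$. We claim that there are a proper closed connected subgroup $H$ and a smooth function $u\neq0$ such that $Au=0$ and each $|\nabla^ju|$ is left $H$-invariant and integrable on $H\backslash G$.

If $\pi$ has infinite dimension, it is induced from a character of such a subgroup $H$. It then acts by right translations on functions on $G$ whose modulus is left $H$-invariant, and its smooth vectors are Schwartz functions in the coordinates of $H\backslash G$; see~\cite[\S4.1]{CG}. We take $u=\xi$. Otherwise $\pi=e^{i\lambda}$ for a non-zero homomorphism $\lambda:G\to\bR$, and $\xi\in V$. We take $H=\ker\lambda$ and $u=\varphi(\lambda)\xi$, with $\varphi\in C_c^\infty(\bR)$ non-zero. As $A$ is a combination of products of $k$ horizontal fields, $Au=i^{-k}\varphi^{(k)}(\lambda)\pi(A)\xi=0$. The claim is proved.

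The invariant measure of $H\backslash G$ is infinite. If $\nabla^ju=0$ for some $j\geq1$, then $\nabla^{j-1}u$ is constant and integrable on $H\backslash G$, hence zero. It follows that $\nabla^{k-1}u\neq0$.

Let $p=Q/(Q-1)$ and $\rho\geq1$. We apply~\eqref{eq_sobolev} to $\psi^{(2\rho)}u$, where $\psi$ is smooth and $1_{B(1/2)}\leq\psi\leq1_{B(1)}$. Since $Au=0$, the Leibniz rule gives
\begin{equation}\label{eq_reverse}
\|\nabla^{k-1}u\|_{L^p(B(\rho))}\leq\frac C\rho\sum_{j<k}\|\nabla^ju\|_{L^1(B(2\rho))} .
\end{equation}
Let $v(\rho)$ be the Haar measure in $H$ of $H\cap B(\rho)$. For $x\in G$, the set $\{h\in H:hx\in B(\rho)\}$ has measure at most $v(2\rho)$, and at least $v(\rho/2)$ if $|x|\leq\rho/2$. Integrating first over $H$ in~\eqref{eq_reverse}, we obtain for large $\rho$
$$
v(\rho/2)^{1/p}\leq C\rho^{-1}v(4\rho).
$$
The ball $B(4\rho)$ is covered by a bounded number of left translates of $B(\rho/4)$, so $v(4\rho)\leq Cv(\rho/2)$. Therefore $v(\rho/2)\geq c\rho^Q$.

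On the other hand, the volume $C\rho^Q$ of $B(\rho)$ is at least $v(\rho/2)$ times the measure of the image of $B(\rho/2)$ in $H\backslash G$. This last measure tends to infinity with $\rho$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
If $A$ is Rockland and cancelling, we apply Theorem~\ref{thm_graded} with $T=\nabla^{k-1}$ and $\ell=1$.

Conversely, assume~\eqref{eq_sobolev}. Then $A$ is Rockland by Proposition~\ref{prop_rockland}. Let $e\in E_A$. By Theorem~\ref{thm_graded} and~\eqref{eq_limit}, $\nabla^{k-1}u_m$ tends to $0$ in the sense of distributions. Since $G$ is stratified, $A=A'\nabla^{k-1}$ for a system $A'$ of degree~$1$. Hence $e\delta_0=\lim Au_m=0$, and $e=0$.
\end{proof}

\section{Applications}\label{sec_app}

In this section, we compare our criterion with those based on compatibility operators, and we apply it to two families of systems.

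\subsection{Compatibility operators}

If $L$ is a matrix of left-invariant differential operators and $e\in E$, we view $Le$ as a column with entries in the enveloping algebra.

\begin{lemma}\label{lem_compatibility}
If $A$ is Rockland and $LA=0$, then $Le=0$ for every $e\in E_A$.
\end{lemma}

\begin{proof}
We have $L(e\delta_0)=\lim LAu_m=0$, with $u_m$ as in Proposition~\ref{prop_alternative}.
\end{proof}

If the commutative symbol of $L$ is cocancelling, then $Le\neq0$ for $e\neq0$. So the Rockland systems treated in~\cite{VSY} are cancelling. Moreover, characters belong to $\Gh$. A Rockland system is therefore cancelling as soon as its commutative symbol satisfies~\eqref{eq_euclid}, and no operator $L$ has to be constructed. This last condition is far from necessary:

\begin{corollary}
A Rockland system $A=(A_1,\dots,A_d)$ acting on scalar functions is cancelling if two of its components are linearly independent. In particular, if $G$ is stratified and $Z$ is any non-zero element of $\fg_2$, then
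$$
\|\nabla u\|_{Q/(Q-1)}\leq C\Big(\Big\|\sum_iX_i^2u\Big\|_1+\|Zu\|_1\Big),\qquad u\in C_c^\infty(G).
$$
\end{corollary}

\begin{proof}
Suppose that $E_A$ contains $e\neq0$. After a change of basis, $e=(1,0,\dots,0)$, and then $A_1\neq0$ by the definition of $E_A$. The enveloping algebra is a Noetherian ring without zero divisors, so it satisfies the Ore condition. For $j\geq2$, there are thus $L_j\neq0$ and $L_j'$ with $L_jA_j=L_j'A_1$. Lemma~\ref{lem_compatibility}, applied to $f\mapsto L_jf_j-L_j'f_1$, gives $L_j'=0$. Hence $A_j=0$ for all $j\geq2$, and the original components are proportional.
\end{proof}

For this example, the commutative symbol is $(-|\xi|^2,0)$, whose range always contains $(1,0)$. The criterion of~\cite{VSY} does not apply to it.

\subsection{The tangential Cauchy--Riemann complex}

Let $Z_1,\dots,Z_n$ be the standard left-invariant holomorphic vector fields on $\bH_n$, for which $Q=2n+2$. On functions with values in $\Lambda^{0,q}$, we consider
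$$
\db=\sum_j\bar Z_j\,d\bar z_j\wedge\qquad\text{and}\qquad\db^*=-\sum_jZ_j\,\iota_j ,
$$
where $\iota_j$ is the adjoint of $d\bar z_j\wedge$.

\begin{corollary}\label{cor_CR}
Let $n\geq2$ and $1\leq q\leq n-1$. Every smooth compactly supported $(0,q)$-form $u$ on $\bH_n$ satisfies
$$
\|u\|_{Q/(Q-1),1}+\big\||x|^{-1}u\big\|_1\leq C\big(\|\db u\|_1+\|\db^*u\|_1\big).
$$
\end{corollary}

\begin{proof}
Let $A=(\db,\db^*)$. The operator $A^*A$ is the Kohn Laplacian, which acts on each coefficient as a Folland--Stein operator~\cite{FS74}. Its symbol is positive at the non-trivial characters. In the Schr\"odinger representations, its eigenvalues are positive multiples of $2j+n\pm(n-2q)$, $j=0,1,\dots$, and these numbers are positive. So $A$ is Rockland.

Let $(e',e'')\in E_A$, with $e'\in\Lambda^{0,q+1}$ and $e''\in\Lambda^{0,q-1}$. If $q\leq n-2$, Lemma~\ref{lem_compatibility} and $\db^2=0$ give $d\bar z_j\wedge e'=0$ for all $j$, so $e'=0$. In the same way, $e''=0$ if $q\geq2$.

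Suppose that $q=1$, so that $e''\in\bC$. In one of the Schr\"odinger representations, the $\pi(\bar Z_j)$ are annihilation operators; let $\xi_0$ be the vacuum vector. It is orthogonal to the range of every $\pi(Z_j)$, so $(0,\xi_0)$ is orthogonal to $\Ran\pi(A)$. It must then be orthogonal to $(e',e'')\otimes\xi_0$, which gives $e''=0$. If $q=n-1$, the same argument in the conjugate representation, where the $\pi(Z_j)$ annihilate the vacuum, gives $e'=0$.

Thus $A$ is cancelling, and we apply Theorem~\ref{thm_graded} with $T=\id$ and $\ell=1$.
\end{proof}

\begin{remark}
For $n=2$ and $q=1$, the system $A$ is a $2\times2$ matrix, and $AA^*$ is diagonal with non-zero entries. If $LA=0$ for a differential operator $L$, then $LAA^*=0$ and so $L=0$. The inequality of Corollary~\ref{cor_CR} therefore holds for a system which has no compatibility operator at all. It is due entirely to the symbol $\id-P$, which is here the symbol of a pair of Szeg\H o projections. On $\bR^n$, a square elliptic system is never cancelling.
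\end{remark}

\begin{thebibliography}{99}

\bibitem{ASW} R. Ayoush, D. Stolyarov and M. Wojciechowski, \emph{Sobolev martingales}, Rev. Mat. Iberoam. \textbf{37} (2021).

\bibitem{BFP} A. Baldi, B. Franchi and P. Pansu, \emph{$L^1$-Poincar\'e inequalities for differential forms on Euclidean spaces and Heisenberg groups}, Adv. Math. \textbf{366} (2020).

\bibitem{BB} J. Bourgain and H. Brezis, \emph{New estimates for elliptic equations and Hodge type systems}, J. Eur. Math. Soc. \textbf{9} (2007).

\bibitem{BVS} P. Bousquet and J. Van Schaftingen, \emph{Hardy--Sobolev inequalities for vector fields and canceling linear differential operators}, Indiana Univ. Math. J. \textbf{63} (2014).

\bibitem{CVS} S. Chanillo and J. Van Schaftingen, \emph{Subelliptic Bourgain--Brezis estimates on groups}, Math. Res. Lett. \textbf{16} (2009).

\bibitem{CG} L. Corwin and F. P. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge University Press, 1990.

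\bibitem{DH} S. Dave and S. Haller, \emph{The heat asymptotics on filtered manifolds}, J. Geom. Anal. \textbf{30} (2020).

\bibitem{DGMV} G. De Philippis, A. Gervani, A. Massaccesi and D. Vittone, \emph{$\mathcal A$-free measures and the Rank-one Theorem in Carnot groups}, arXiv:2609.25895.

\bibitem{FF} C. Fermanian-Kammerer and V. Fischer, \emph{Defect measures on graded Lie groups}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020). Section numbers refer to the arXiv version of July 2017.

\bibitem{FR} V. Fischer and M. Ruzhansky, \emph{Quantization on nilpotent Lie groups}, Progress in Mathematics 314, Birkh\"auser, 2016.

\bibitem{FS74} G. B. Folland and E. M. Stein, \emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. \textbf{27} (1974).

\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

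\bibitem{HeSi} W. Hebisch and A. Sikora, \emph{A smooth subadditive homogeneous norm on a homogeneous group}, Studia Math. \textbf{96} (1990).

\bibitem{HN} B. Helffer and J. Nourrigat, \emph{Caract\'erisation des op\'erateurs hypoelliptiques homog\`enes invariants \`a gauche sur un groupe de Lie nilpotent gradu\'e}, Comm. Partial Differential Equations \textbf{4} (1979).

\bibitem{HS} F. Hernandez and D. Spector, \emph{Fractional integration and optimal estimates for elliptic systems}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem{Hu} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. \textbf{78} (1984).

\bibitem{LS} L. Lanzani and E. M. Stein, \emph{A note on div curl inequalities}, Math. Res. Lett. \textbf{12} (2005).

\bibitem{Ra} B. Rai\c t\u a, \emph{Critical $L^p$-differentiability of $BV^{\mathbb A}$-maps and canceling operators}, Trans. Amer. Math. Soc. \textbf{372} (2019).

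\bibitem{St} D. Stolyarov, \emph{Hardy--Littlewood--Sobolev inequality for $p=1$}, Sb. Math. \textbf{213} (2022).

\bibitem{VS} J. Van Schaftingen, \emph{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. \textbf{15} (2013).

\bibitem{VSY} J. Van Schaftingen and P.-L. Yung, \emph{Limiting Sobolev and Hardy inequalities on stratified homogeneous groups}, Ann. Fenn. Math. \textbf{47} (2022).

\bibitem{WY} Y. Wang and P.-L. Yung, \emph{A subelliptic Bourgain--Brezis inequality}, J. Eur. Math. Soc. \textbf{16} (2014).

\bibitem{Yu} P.-L. Yung, \emph{Sobolev inequalities for $(0,q)$ forms on CR manifolds of finite type}, Math. Res. Lett. \textbf{17} (2010).

\end{thebibliography}

\end{document}
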